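\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pt}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\GG}{\mathrm{G}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inj}{inj}

\begin{document}
\title[The Laplacian flow with small torsion]{Convergence of the Laplacian flow
for closed \texorpdfstring{$\GG_2$}{G2} structures with small torsion}
\author{Claude}
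\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a scale-invariant criterion for the Laplacian flow on a compact
$7$-manifold to exist for all time and converge to a torsion-free $\GG_2$
structure. The initial closed $\GG_2$ structure must be $C^0$-close to a structure
with curvature and torsion bounded at some scale $r$, and the squared
$L^2$-distance from its dual $4$-form to the closed forms must be small compared
with the volume of every ball of radius $r$. The smallness constant is absolute,
and no torsion-free structure is assumed to exist. It follows that the flow
converges under the hypotheses of Joyce's existence theorem. This gives a
parabolic proof of that theorem and extends it to collapsed manifolds. It also
follows that torsion-free structures are dynamically stable in a neighbourhood
whose size does not depend on any spectral gap.
\end{abstract}

\maketitle

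\section{Introduction}

The Laplacian flow was proposed as a way of producing torsion-free $\GG_2$
structures from closed ones. The known stability theorems for the flow start from
a torsion-free structure that is already given, and show that it attracts some
neighbourhood of itself. In this article we prove a convergence theorem whose
hypotheses involve only the initial value and whose constants do not depend on the
manifold. It contains the stability theorems, and it applies to the closed
$\GG_2$ structures that arise in the gluing constructions of compact manifolds
with holonomy $\GG_2$.

\medskip

Throughout, $M$ is a compact connected $7$-manifold and all tensors are smooth. A
$\GG_2$ structure is a positive $3$-form $\varphi$ on $M$. It determines a metric
$g_\varphi$, an orientation, and a $4$-form $\Theta(\varphi)=*_\varphi\varphi$. It
is torsion-free if $\varphi$ and $\Theta(\varphi)$ are both closed, and then
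$g_\varphi$ is Ricci-flat with holonomy in $\GG_2$. Bryant's Laplacian flow
\cite{Bryant} is
\begin{equation}\label{flow}
 \pt_t\varphi=\Delta_\varphi\varphi,\qquad d\varphi=0,\qquad \varphi(0)=\varphi_0,
\end{equation}
where $\Delta_\varphi$ is the Hodge Laplacian of $g_\varphi$. Bryant and Xu
\cite{BX} proved short-time existence and uniqueness. The flow preserves the
cohomology class and increases Hitchin's functional
$\Vol(\varphi)=\Vol(M,g_\varphi)$, whose critical points in a class are the
torsion-free structures \cite{Hitchin}.

The basic existence result for torsion-free structures is due to Joyce
\cite{Joyce96}, \cite[Theorem 11.6.1]{Joyce}. We quote it in the form given in
\cite[\S2.3]{JK}.

\begin{thm}[Joyce]\label{thm-joyce}
Given $\alpha,K_1,K_2,K_3>0$, the following holds for all sufficiently small $r>0$.
Let $\varphi_0$ be a closed $\GG_2$ structure on a compact $7$-manifold with
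$\inj\geq K_2r$ and $|Rm|\leq K_3r^{-2}$. Suppose that there is a closed $4$-form
$\chi$ such that $\rho=\Theta(\varphi_0)-\chi$ satisfies
\[
 \|\rho\|_{L^2}\leq K_1r^{7/2+\alpha},\qquad \|\rho\|_{C^0}\leq K_1r^{\alpha},\qquad
 \|d\rho\|_{L^{14}}\leq K_1r^{-1/2+\alpha}.
\]
Then $[\varphi_0]$ contains a torsion-free $\GG_2$ structure.
\end{thm}

The basic convergence result for the flow confirms an expectation of Bryant.

\begin{thm}[Lotay--Wei, Li--Li]\label{thm-known}
Every torsion-free $\GG_2$ structure $\bar\varphi$ on $M$ has a
$C^0$-neighbourhood $\mathcal U$ such that, for
$\varphi_0\in\mathcal U\cap[\bar\varphi]$, the flow \eqref{flow} exists for all
time and converges smoothly to a point of $\Diff^0(M)\cdot\bar\varphi$.
\end{thm}

Lotay and Wei \cite{LW} proved this for a $C^9$-neighbourhood, and C.~Li and Y.~Li
\cite{LL} recently obtained the $C^0$ statement by adding a short-time smoothing
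estimate. A version in H\"older spaces appears in the earlier preprint of Xu and Ye
\cite{XY}. That preprint also announces, without a statement, a result for initial
values with small torsion; we do not know of its having appeared.

The size of $\mathcal U$ in \cite{LW,LL} depends on $\bar\varphi$, in particular
through the first eigenvalue of the Laplacian on exact $3$-forms. In a gluing
construction this eigenvalue, measured at the curvature scale, tends to zero as the
torsion does. So, although Theorems \ref{thm-joyce} and \ref{thm-known} can be
combined (see \cite[Corollary 1.4]{LW} and \cite[Corollary 1.3]{LL}), they do not
show that the flow converges under Joyce's hypotheses. Lotay and Wei
\cite[\S1]{LW} asked for a proof of convergence that uses only the flow, does not
rely on Joyce's theorem, and works under optimal conditions.

To state our answer, we measure the torsion of a closed $\GG_2$ structure by
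\[
 \cD(\varphi)=\min\big\{\|\Theta(\varphi)-\chi\|^2_{L^2(g_\varphi)}\,:\,
 \chi\in\Omega^4(M),\ d\chi=0\big\}.
\]
Since $\Theta(\varphi)$ is coclosed, the minimum is attained at its harmonic part.
The quantity $\cD$ is invariant under diffeomorphisms, scales like a volume, and
vanishes exactly when $\varphi$ is torsion-free. For any $\GG_2$ structure $\sigma$
we put
\[
 v_\sigma(r)=\inf_{p\in M}\Vol_{g_\sigma}B_{g_\sigma}(p,r).
\]

\begin{thm}\label{thm-main}
There are absolute constants $\epsilon,C>0$ with the following property. Let
$r>0$, and let $\sigma$ be a $\GG_2$ structure on $M$, not necessarily closed, with
$|Rm|\leq r^{-2}$ and $|\nabla\sigma|\leq r^{-1}$ with respect to $g_\sigma$. Let
$\varphi_0$ be a closed $\GG_2$ structure such that
\begin{equation}\label{hyp}
 \|\varphi_0-\sigma\|_{C^0(g_\sigma)}\leq\epsilon
 \qquad\text{and}\qquad \cD(\varphi_0)\leq\epsilon\,v_\sigma(r).
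\end{equation}
Then the Laplacian flow $\varphi(t)$ starting at $\varphi_0$ exists for all
$t\geq0$ and converges exponentially, in every $C^k$-norm, to a torsion-free
$\GG_2$ structure $\varphi(\infty)\in[\varphi_0]$ with
\[
 0\leq\Vol(\varphi(\infty))-\Vol(\varphi_0)\leq C\,\cD(\varphi_0).
\]
Moreover, given $\nu>0$, if \eqref{hyp} holds with a constant $\epsilon$ that is
small enough in terms of $\nu$ alone, then for each $t\in[0,\infty]$ the orbit
$\Diff^0(M)\cdot\varphi(t)$ contains a form within $C^0$-distance $\nu$ of $\sigma$.
\end{thm}

The theorem assumes no bound on any derivative of $\varphi_0$, and none on the
injectivity radius, diameter, topology or spectrum of $M$. The exponential rate
does depend on the spectrum. Taking $\sigma=\varphi_0$ gives the dynamical form of
Joyce's theorem.

\begin{cor}\label{cor-joyce}
There is an absolute constant $\epsilon>0$ such that if a closed $\GG_2$ structure
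$\varphi_0$ on $M$ satisfies
\[
 |Rm|\leq r^{-2}\qquad\text{and}\qquad \cD(\varphi_0)\leq\epsilon\,v_{\varphi_0}(r)
\]
for some $r>0$, then the Laplacian flow starting at $\varphi_0$ exists for all time
and converges smoothly to a torsion-free $\GG_2$ structure. In particular, this
conclusion holds under the hypotheses of Theorem \ref{thm-joyce}, for $r$ small in
terms of $\alpha,K_1,K_2,K_3$, even if the $C^0$ and $L^{14}$ bounds are omitted.
\end{cor}

Thus the flow converges when started at the approximate solutions of Joyce
\cite{Joyce} or Joyce--Karigiannis \cite{JK} with small gluing parameter. The same
is true for twisted connected sums \cite{Kovalev,CHNP} with a long neck, where the
local geometry is bounded and $\cD$ is exponentially small. Theorem
\ref{thm-joyce} is not used in the proof, so it is reproved here, with the
injectivity radius replaced by the volume of balls. (Joyce also shows that his
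solution is within $O(r^\alpha)$ of $\varphi_0$ in $C^0$; we obtain closeness but
not this rate.) The condition on $\cD$ is sharp up to the value of the constant, in
the sense that the corollary is false with $\epsilon=7$; see Remark
\ref{rem-sharp}.

Taking $\sigma$ torsion-free gives a uniform version of Theorem \ref{thm-known}.

\begin{cor}\label{cor-stab}
There is an absolute constant $\epsilon>0$ with the following property. Let
$\bar\varphi$ be a torsion-free $\GG_2$ structure on $M$ with $|Rm|\leq r^{-2}$,
and let $\varphi_0$ be a closed $3$-form with
\[
 \|\varphi_0-\bar\varphi\|_{C^0}\leq\epsilon,\qquad
 \|\varphi_0-\bar\varphi\|_{L^2}^2\leq\epsilon\,v_{\bar\varphi}(r).
\]
Then the Laplacian flow starting at $\varphi_0$ exists for all time and converges
smoothly to a torsion-free $\GG_2$ structure. If $\varphi_0\in[\bar\varphi]$, the
limit lies in $\Diff^0(M)\cdot\bar\varphi$.
\end{cor}

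The main new ingredient is a monotone functional. Fix a closed $\GG_2$ structure
$\sigma$ and a closed $4$-form $\chi$ near $\Theta(\sigma)$. The volume form, as a
function of $\varphi$, is concave in $27$ directions and convex in $8$. The $8$
directions are detected by $\varphi\wedge\chi$ and $\varphi\wedge\sigma$, so adding
suitable squares to $-\Vol$ gives a functional that is uniformly convex in $L^2$.
We build a DeTurck vector field from the same two wedge products, and show that the
functional decreases along the resulting flow. The computation uses only Stokes'
theorem and linear algebra. It has no curvature term, and this is why no spectral
gap is needed.

Several other ingredients are borrowed. Comparing $\Theta(\varphi)$ with a closed
$4$-form, and pairing a global $L^2$ estimate with local regularity, are ideas of
Joyce. Our vector field is modelled on the gauge of Xu and Ye \cite{XY}; the
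difference is the use of $\chi$. Stability in $L^2\cap L^\infty$ without a spectral
gap is known for the Ricci flow on Euclidean and ALE spaces \cite{SSS,DK}.
Proposition \ref{prop-short} is a uniform version of the smoothing estimate in
\cite{LL}, whose Ricci flow analogues are in \cite{Simon,KL}. The weight in
Proposition \ref{prop-defect} is of a kind used in \cite{Shi,Simon}.

\medskip

The article is arranged as follows. In \S\ref{sec-prelim} we recall the algebra of
$\GG_2$ structures and define the gauge-fixed flow. In \S\ref{sec-short} we show
that in unit time the flow smooths the initial value and increases $\cD$ by at most
a fixed factor. In \S\ref{sec-long} we introduce the monotone functional and
control the flow for all later times. Theorem \ref{thm-main} and its corollaries
are proved in \S\ref{sec-proof}.

\section{Preliminaries}\label{sec-prelim}

The letters $C,c$ denote positive absolute constants which may change from line to
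line, and $C_j$ may also depend on the integer $j$. We follow the conventions of
\cite{Bryant}, where the standard facts below can be found; see also
\cite[Chapter 10]{Joyce}.

A $3$-form $\varphi$ is positive if at each point it is linearly equivalent to
\[
 \phi=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.
\]
Write $\psi=\Theta(\varphi)$, and for the moment use $g_\varphi$ to define $*$ and
norms and to identify vectors with $1$-forms. There are orthogonal splittings
$\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ and
$\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$. Here $\Lambda^2_7$
consists of the forms $Y\lrcorner\varphi$, which satisfy
\begin{equation}\label{alg1}
 (Y\lrcorner\varphi)\wedge\psi=3*Y,\qquad
 (Y\lrcorner\varphi)\wedge\varphi=2\,Y\wedge\psi,\qquad
 *(Y\wedge\psi)=Y\lrcorner\varphi,
\end{equation}
while $\beta\wedge\psi=0$ and $\beta\wedge\varphi=-*\beta$ for
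$\beta\in\Lambda^2_{14}$. Hence every $2$-form $\beta$ satisfies
\begin{equation}\label{alg2}
 *(\beta\wedge\varphi)=\big(*(\beta\wedge\psi)\big)\lrcorner\varphi-\beta,\qquad
 \beta\wedge\beta\wedge\varphi=\big(|\beta\wedge\psi|^2-|\beta|^2\big)\vol_\varphi.
\end{equation}

The derivative of $\vol_\varphi$ in the direction of a $3$-form $\theta$ is
$\frac13\theta\wedge\psi$, and
$D\Theta_\varphi=*(\frac43\pi_1+\pi_7-\pi_{27})$. If
$u_0=\frac13*(\theta\wedge\psi)$ and $\xi=\frac12*(\varphi\wedge\theta)$, then
$\pi_1\theta=\frac37u_0\varphi$ and $\pi_7\theta=\frac12*(\xi\wedge\varphi)$.
Therefore
\begin{align}
 D\Theta_\varphi(\theta)&=-*\theta+u_0\psi+\xi\wedge\varphi,\label{DTheta}\\
 \theta\wedge D\Theta_\varphi(\theta)
 &=\big(3u_0^2+2|\xi|^2-|\theta|^2\big)\vol_\varphi.\label{hessian}
\end{align}

If $\varphi$ is closed, its torsion form $\tau=d^*_\varphi\varphi=-*d\psi$ takes
values in $\Lambda^2_{14}$, so that
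\begin{equation}\label{torsion}
 d\psi=-*\tau=\tau\wedge\varphi,\qquad \tau\wedge\psi=0.
\end{equation}
In this case $|\nabla\varphi|\leq C|\tau|$ and the scalar curvature is
$-\frac12|\tau|^2$. Along the Laplacian flow we have $\pt_t\varphi=d\tau$ and
\begin{equation}\label{evol}
 \pt_t\vol_\varphi=\tfrac13|\tau|^2\vol_\varphi,\qquad
 \pt_t\psi=-\Delta_\varphi\psi+\tfrac13|\tau|^2\psi.
\end{equation}

\medskip

We next describe the backgrounds that we shall use. Let $B_R\subset\R^7$ be the
ball of radius $R$ about $0$, and let $m\in\{3,5\}$. A pair $(\sigma,\chi)$,
consisting of a $\GG_2$ structure and a $4$-form, is called
\emph{$(\kappa,m)$-flat} if for each $p\in M$ there is a local diffeomorphism
$F:B_4\to M$ with $F(0)=p$ and
\[
 \|F^*\sigma-\phi\|_{C^m(B_4)}+\|F^*\chi-\Theta(\phi)\|_{C^m(B_4)}\leq\kappa .
\]
We call $F$ a chart at $p$, although it need not be injective. The pair is
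\emph{closed} if $d\sigma=0$ and $d\chi=0$. The number $\kappa$ is always assumed
to be smaller than a suitable absolute constant. If $0<\ell\leq1$, then
$(\ell^{-3}\sigma,\ell^{-4}\chi)$ is again $(\kappa,m)$-flat, with charts
$x\mapsto F(\ell x)$.

Once a pair is fixed, the symbols $*$, $d^*$, $\Delta$, $\nabla$, $Rm$, the balls
$B(p,\ell)$, and all norms and integrals refer to $g_\sigma$ unless marked
otherwise. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner
product, $\fint$ for an average, and
\[
 \rho=*\sigma-\chi .
\]
Flatness gives $|Rm|+|\nabla\sigma|+|\nabla\chi|+|\rho|\leq C\kappa$. By the
Bishop--Gromov inequality, balls of radius at most $10$ satisfy volume doubling
with an absolute constant.

\begin{lem}\label{lem-average}
If $F$ is a chart at $p$ for a $(\kappa,m)$-flat pair and $f\geq0$, then
\[
 \int_{B_{1/2}}f\circ F\,dx\leq C\fint_{B(p,1)}f .
\]
\end{lem}
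\begin{proof}
We may assume that $F$ changes lengths by a factor of at most $1.1$, so that
$F(B_{1/2})\subset B(p,1)$. Suppose that a point $q$ has $n\geq1$ distinct
preimages in $B_{1/2}$. Any $q'\in B(p,1)$ is joined to $q$ by a path of length
less than $2$. This path lifts from each of the $n$ preimages, the lifts stay in
$B_3$, and their endpoints are distinct by uniqueness of lifts. So every point of
$B(p,1)$ has at least $n$ preimages in $B_3$. The area formula gives
$n\Vol B(p,1)\leq C$, and a second application of it gives the lemma.
\end{proof}

\begin{lem}\label{lem-smooth}
For each small $\kappa>0$ there is $\ell=\ell(\kappa)\in(0,1]$ with the following
property. If $\sigma$ is a $\GG_2$ structure on $M$ with $|Rm|\leq1$ and
$|\nabla\sigma|\leq1$, then there is a $\GG_2$ structure $\sigma'$ such that
\[
 |\sigma'-\sigma|\leq\kappa,\qquad v_{\sigma'}(\ell)\geq c\,\ell^7v_\sigma(1),
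\]
and $(\ell^{-3}\sigma',\ell^{-4}\Theta(\sigma'))$ is $(\kappa,5)$-flat. If $\sigma$
is torsion-free, we can take $\sigma'=\sigma$.
\end{lem}
\begin{proof}
The Ricci flow starting at $g_\sigma$ exists up to an absolute time $t_0$, with
$|\nabla^jRm|\leq C_jt^{-j/2}$ \cite{BMR,Shi}. Let $g'$ be its value at $t_0$.
Integrating the evolution of the metric and the connection gives
$cg_\sigma\leq g'\leq Cg_\sigma$ and $|\nabla'-\nabla|\leq C$, so
$|\nabla'\sigma|\leq C$. All derivatives of the curvature of $g'$ are bounded.
Hence each exponential map $\exp'_p$ is a local diffeomorphism on a ball $B_{r_0}$
of absolute radius, and on that ball the pulled-back metric is uniformly equivalent
to the Euclidean one and has $j$-th derivatives bounded by $C_j$
\cite[\S4]{Hamilton}.

Fix a radial bump function $k\geq0$ on $\R^7$, of integral $1$ and supported in
$B_1$. For small $s>0$ put
\[
 \sigma'(x)=\int_{T_xM}k(w)\,\Pi_{sw}\,\sigma(\exp'_x(sw))\,dw,
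\]
where $\Pi_{sw}$ is $g'$-parallel transport back to $x$ along the geodesic. Then
$|\sigma'-\sigma|\leq Cs$, and we fix $s$ so that $Cs\leq\kappa$. If $\sigma$ is
torsion-free, then $g'=g_\sigma$ and $\sigma'=\sigma$.

This construction commutes with local isometries, so it can be computed in
$B_{r_0}$. The substitution $y=\exp'_x(sw)$ expresses it there as integration of
$\sigma$ against a smooth kernel, and shows that $|\pt^j\sigma'|\leq C_js^{-j}$ on
$B_{r_0/2}$. Choose a linear map $L:\R^7\to T_pM$ with $L^*\sigma'(p)=\phi$. Both
$L$ and $L^{-1}$ are bounded by $C$. In the chart $x\mapsto\exp'_p(\ell Lx)$ the
form $\ell^{-3}\sigma'$ is within $C\ell/s$ of $\phi$ in $C^5(B_4)$, provided
$\ell\leq cs$. This gives the flatness when $\ell/s$ is a small multiple of
$\kappa$. Finally,
$v_{\sigma'}(\ell)\geq\frac12v_\sigma(\ell/2)\geq c\ell^7v_\sigma(1)$ by the
Bishop--Gromov inequality.
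\end{proof}

We can now define the gauge-fixed flow associated with a $(\kappa,m)$-flat pair
$(\sigma,\chi)$. For $\varphi=\sigma+\theta$ with $|\theta|$ small, set
\begin{equation}\label{gauge}
 u=\tfrac13*(\theta\wedge\chi),\qquad \xi=\tfrac12*(\sigma\wedge\theta),\qquad
 V=du+\curl\xi,
\end{equation}
where $\curl\xi=*(d\xi\wedge*\sigma)$ and $V$ is regarded as a vector field by means
of $g_\sigma$. We keep the notation $\psi=\Theta(\varphi)$ and
$\tau=d^*_\varphi\varphi$. The flow is
\begin{equation}\label{gflow}
 \pt_t\varphi=\Delta_\varphi\varphi+\cL_V\varphi=d(\tau+V\lrcorner\varphi),\qquad
 d\varphi=0 .
\end{equation}
If $\varphi(t)$ solves \eqref{gflow} and $f_t$ is the flow of $-V$ with
$f_0=\mathrm{id}$, then $f_t^*\varphi(t)$ solves \eqref{flow}.

\begin{lem}\label{lem-structure}
For any $\varphi=\sigma+\theta$ with $|\theta|$ small, closed or not, the $2$-form
$G=\tau+V\lrcorner\varphi-d\xi+d^*\varphi$ can be written as
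\[
 G=A(\theta,\rho)\nabla\theta+A'(\theta,\rho)(\nabla\sigma,\nabla\chi).
\]
Here $A$ and $A'$ are linear maps which, in a frame adapted to $\sigma$, are
universal smooth functions of $(\theta,\rho)$, and $A(0,0)=0$.
\end{lem}
\begin{proof}
The form of $G$ follows from \eqref{gauge} and the chain rule
$\nabla\psi=D\Theta_\varphi(\nabla\sigma+\nabla\theta)$. To find $A(0,0)$ we may
linearise $G$ at $\theta=0$ on $\R^7$, with $\sigma=\phi$ and $\chi=*\phi$. By
\eqref{DTheta}, \eqref{alg1} and \eqref{alg2}, the linearisation of $\tau$ is
\[
 -*d\big(-*\theta+u*\phi+\xi\wedge\phi\big)
 =-d^*\theta-du\lrcorner\phi-(\curl\xi)\lrcorner\phi+d\xi .
\]
This cancels the linearisation $V\lrcorner\phi-d\xi+d^*\theta$ of the other terms.
\end{proof}

It follows that the quasilinear system
\begin{equation}\label{ext}
 \pt_t\varphi=-\Delta\varphi+dG
\end{equation}
is strongly parabolic on all $3$-forms with $|\theta|$ small. It therefore has a
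unique smooth solution for a short time \cite[Chapter 15]{Taylor}. A solution
satisfies $\pt_td\varphi=-\Delta d\varphi$, so it remains closed if it is closed
initially, and for closed forms \eqref{ext} is the same as \eqref{gflow}. By the
Weitzenb\"ock formula and Lemma \ref{lem-structure}, we can write \eqref{ext} as
\begin{equation}\label{divform}
\begin{gathered}
 \pt_t\theta=\nabla^a(\nabla_a\theta+P_a)+R,\\
 |P|\leq C(|\theta|+\kappa)|\nabla\theta|+C\kappa,\qquad |R|\leq C\kappa .
\end{gathered}
\end{equation}

\section{Estimates for \texorpdfstring{$t\leq1$}{t<1}}\label{sec-short}

In this section $(\sigma,\chi)$ is a $(\kappa,m)$-flat pair, not necessarily
closed, and $\varphi=\sigma+\theta$ solves \eqref{gflow}. The aim is to produce a
closed flat pair at time $1$.

Two small absolute constants will be used. The first, $\delta$, is chosen small
enough for the proofs of Lemma \ref{lem-local}, Proposition \ref{prop-short} and
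Lemmas \ref{lem-convex} and \ref{lem-mono}. The second, $\kappa_0$, is then chosen
much smaller than $\delta$. In this section and the next we assume that
$\kappa\leq\kappa_0$.

\begin{lem}\label{lem-local}
Let $0<\ell\leq1$, and suppose that $|\theta|+\ell|\nabla\theta|\leq\delta$ on
$M\times[t-\ell^2,t]$. Then for every $p\in M$,
\[
 \sum_{j=0}^{m-1}\ell^j|\nabla^j\theta|(p,t)\leq C\kappa
 +C\sup_{t-\ell^2\leq s\leq t}\Big(\fint_{B(p,\ell)}|\theta(s)|^2\Big)^{1/2}.
\]
Moreover, each space-time derivative of $\theta$ at time $t$ is bounded by a
constant depending only on its order, on $\ell$ and on $(M,\sigma,\chi)$.
\end{lem}
\begin{proof}
By parabolic rescaling we may take $\ell=1$. In a chart at $p$, equation
\eqref{ext} has the form
\begin{equation}\label{local}
 \pt_t\theta-\sum_i\pt_i^2\theta
 =a(x,\theta)\,\pt^2\theta+b(x,\theta,\pt\theta)\,\pt\theta+h(x,\theta).
\end{equation}
On the range of values under consideration, $a$ and $b$ are bounded in $C^{m-2}$ as
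functions of their arguments, and $|a|\leq C\delta$ by Lemma \ref{lem-structure}.
Each term of $h$ contains a first or second derivative of the coefficients of
$\sigma$ or $\chi$, so $\|h\|_{C^{m-2}}\leq C\kappa$.

Regard \eqref{local} as a linear system for $\theta$ on
$Q=B_{1/2}\times[t-1,t]$, with bounded coefficients and source $h$. Put
$\Lambda=\kappa+\|\theta\|_{L^2(Q)}$, so $\Lambda\leq C$. For small $\delta$ the
term $a\,\pt^2\theta$ is absorbed by the $L^n$ estimate for the heat operator, for
each of the exponents $n=2,3,6,18$. So the interior $W^{2,1}_n$ estimates
\cite{LSU} hold for these exponents. Apply them in turn on a sequence of smaller
cylinders with the same top time, using the parabolic Sobolev embedding to pass
from each exponent to the next. This bounds $\theta$ in $W^{2,1}_{18}$ by
$C\Lambda$. Hence $\theta$ and $\pt\theta$ are bounded by $C\Lambda$ in the
parabolic H\"older space of exponent $\frac12$.

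The coefficients of \eqref{local} are now bounded in that H\"older space, and the
source is bounded there by $C\kappa$. Applying the interior Schauder estimates
$m-2$ times, we bound the spatial derivatives of $\theta$ up to order $m-1$ at
$(0,t)$ by $C\Lambda$. The first assertion follows from Lemma \ref{lem-average}.
For the second, cover $M$ by finitely many small coordinate balls and continue the
Schauder iteration, using the smoothness of $\sigma$ and $\chi$.
\end{proof}

Suppose from now on that the initial value $\varphi_0$ is closed and
$|\varphi_0-\sigma|\leq\kappa$. Put $\ell_t=\frac12\min(1,\sqrt t)$. Let
$T^*\in(0,\infty]$ be the supremum of those $T$ for which the solution exists and
satisfies
\[
 |\theta|+2\ell_t|\nabla\theta|\leq\delta\quad\text{on }M\times[0,T].
\]
For $0<t<T^*$, Lemma \ref{lem-local} applies with any $\ell\leq\ell_t$, because
$2\ell_s\geq\ell_t$ when $s\geq t-\ell_t^2$. If $T^*$ is finite, the last assertion
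of the lemma shows that the solution extends smoothly to $T^*$, and hence beyond
it. Consequently,
\begin{equation}\label{continuation}
 T^*<\infty\quad\Longrightarrow\quad
 \sup_{M\times[0,T^*)}\big(|\theta|+2\ell_t|\nabla\theta|\big)=\delta .
\end{equation}

\begin{prop}\label{prop-short}
We have $T^*>1$, and $\sum_{j=0}^{m-1}t^{j/2}|\nabla^j\theta|\leq C\kappa$ on
$M\times(0,1]$.
\end{prop}
\begin{proof}
Fix $0<t<T^*$ with $t\leq1$, and let $\ell=\ell_t$, so that $t=4\ell^2$. Let
$\zeta$ be a Lipschitz cut-off function which equals $1$ on $B(p,\ell)$, vanishes
outside $B(p,2\ell)$, and has $|\nabla\zeta|\leq1/\ell$. Since $\delta$ is small,
$|P|\leq\frac12|\nabla\theta|+C\kappa$ in \eqref{divform}. By Young's inequality, at
times $s\leq t$,
\begin{align*}
 \frac12\frac d{ds}\int\zeta^2|\theta|^2
 &=-\int\langle\nabla\theta+P,\nabla(\zeta^2\theta)\rangle
 +\int\zeta^2\langle R,\theta\rangle\\
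 &\leq C\int_{B(p,2\ell)}\big(\ell^{-2}|\theta|^2+\kappa^2\big).
\end{align*}
Let $N(s)=\sup_p\fint_{B(p,\ell)}|\theta(s)|^2$. By volume doubling, $B(p,2\ell)$
is covered by at most $C$ balls of radius $\ell$, each of volume at most
$C\Vol B(p,\ell)$. Integrating in time and taking the supremum over $p$ gives
\[
 N(s)\leq\kappa^2+C\int_0^s\big(\ell^{-2}N(s')+\kappa^2\big)ds'.
\]
So $N\leq C\kappa^2$ on $[0,t]$ by Gronwall's inequality, and Lemma
\ref{lem-local} gives the stated estimate at time $t$. Since $C\kappa<\delta$,
\eqref{continuation} rules out $T^*\leq1$.
\end{proof}

Proposition \ref{prop-short} bounds the curvature of $\varphi(t)$ only by
$C\kappa/t$, which is not integrable at $t=0$. Nevertheless $\cD$ stays under
control.

\begin{prop}\label{prop-defect}
We have
$\displaystyle\cD(\varphi(1))+\int_0^1\|\tau\|^2dt\leq C\,\cD(\varphi_0)$.
\end{prop}
\begin{proof}
Let $\mu(0)$ be the closed $4$-form that realises $\cD(\varphi_0)$, and solve the
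linear parabolic equation $\pt_t\mu=-\Delta_\varphi\mu+\cL_V\mu$ on $[0,1]$. The
form $d\mu$ satisfies the same equation, so $\mu$ remains closed. Put
$\omega=\psi-\mu$. Then $d\omega=-*_\varphi\tau$, so
\begin{equation}\label{omega-controls}
 \cD(\varphi(t))\leq C\|\omega(t)\|^2,\qquad |\tau|\leq C|\nabla\omega|,\qquad
 \|\omega(0)\|^2\leq C\cD(\varphi_0).
\end{equation}
By \eqref{evol} and Cartan's formula,
\begin{align*}
 \pt_t\omega&=-\Delta_\varphi\omega+\cL_V\omega+\tfrac13|\tau|_\varphi^2\psi\\
 &=-\Delta\omega+d\big((d^*-d_\varphi^*)\omega+V\lrcorner\omega\big)
 +(d^*-d^*_\varphi)d\omega+V\lrcorner d\omega+\tfrac13|\tau|^2_\varphi\psi .
\end{align*}

Let $q=|\nabla\theta|+\kappa$, so that $|\nabla\varphi|+|V|+|\tau|\leq Cq$. In
particular $|\tau|^2\leq Cq|\nabla\omega|$. Since
$d_\varphi^*=\pm*_\varphi d\,*_\varphi$, for any form $\gamma$ we have
\[
 (d^*-d^*_\varphi)\gamma=S^a\nabla_a\gamma+S'\gamma=\nabla_a(S^a\gamma)+S''\gamma,
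\]
where $|S|\leq C|\theta|\leq C\kappa$ and $|S'|+|S''|\leq Cq$. Use the first
expression for $\gamma=\omega$ and the second for $\gamma=d\omega$. Together with
the Weitzenb\"ock formula for $g_\sigma$, this gives
\begin{gather*}
 \pt_t\omega=\nabla^a(\nabla_a\omega+P'_a)+R',\\
 |P'|\leq C\big(\kappa|\nabla\omega|+q|\omega|\big),\qquad
 |R'|\leq C\big(q|\nabla\omega|+\kappa|\omega|\big).
\end{gather*}

Set $X=\int|\nabla\omega|^2$, $Y=\int|\nabla\theta|^2|\omega|^2$ and
$Z=\int|\omega|^2$. Integration by parts and Young's inequality give an absolute
constant $K$ such that
\begin{equation}\label{Zprime}
 \frac{dZ}{dt}\leq-X+K(Y+Z).
\end{equation}
To absorb $Y$ we use \eqref{divform}:
\begin{align*}
 \frac d{dt}\int|\theta|^2|\omega|^2
 ={}&-2\int\big\langle\nabla\theta+P,\nabla(|\omega|^2\theta)\big\rangle
 -2\int\big\langle\nabla\omega+P',\nabla(|\theta|^2\omega)\big\rangle\\
 &+2\int\big(|\omega|^2\langle R,\theta\rangle
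 +|\theta|^2\langle R',\omega\rangle\big).
\end{align*}
When the derivatives are expanded, one term is $-2Y$, and every other term contains
a factor $P$ or an undifferentiated factor $\theta$. Since $|\theta|\leq C\kappa$
and $|P|\leq C\kappa(|\nabla\theta|+1)$, each of these other integrands is at most
$C\kappa(|\nabla\omega|+|\nabla\theta||\omega|+|\omega|)^2$. Thus
\[
 \frac d{dt}\int|\theta|^2|\omega|^2\leq-2Y+C\kappa(X+Y+Z).
\]
Adding $K$ times this to \eqref{Zprime}, we find for small $\kappa$ that
\[
 \frac d{dt}\int(1+K|\theta|^2)|\omega|^2\leq-\tfrac12X+CZ .
\]
Gronwall's inequality gives $Z(1)+\int_0^1X\,dt\leq CZ(0)$, and the proposition
follows from \eqref{omega-controls}.
\end{proof}

\begin{lem}\label{lem-restart}
Suppose in addition that $m=5$ and $\cD(\varphi_0)\leq\kappa^2v_\sigma(1)$. Let
$\sigma_1=\varphi(1)$, and let $\chi_1$ be the $g_{\sigma_1}$-harmonic part of
$\Theta(\sigma_1)$. Then $(\sigma_1,\chi_1)$ is a closed $(C\kappa,3)$-flat pair,
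and $\rho_1=\Theta(\sigma_1)-\chi_1$ satisfies
\[
 \|\rho_1\|^2_{L^2(g_{\sigma_1})}\leq C\,\cD(\varphi_0)\leq C\kappa^2v_{\sigma_1}(1).
\]
\end{lem}
\begin{proof}
By Proposition \ref{prop-short}, $\|F^*\sigma_1-\phi\|_{C^4(B_4)}\leq C\kappa$ in
every chart $F$ of $(\sigma,\chi)$. In particular
$v_{\sigma_1}(1)\geq\frac12v_\sigma(\frac12)\geq cv_\sigma(1)$. The squared norm of
$\rho_1$ equals $\cD(\sigma_1)$, so the displayed estimate follows from Proposition
\ref{prop-defect}. Lemma \ref{lem-average} then gives
$\|F^*\rho_1\|_{L^2(B_{1/2})}\leq C\kappa$.

The form $\rho_1$ solves the elliptic system
$(d+d^*_{\sigma_1})\rho_1=d\Theta(\sigma_1)$. In a chart, the coefficients of this
system are bounded in $C^3$ and the right-hand side has $C^3$-norm at most
$C\kappa$. The interior Schauder estimates bound $\rho_1$ and its first three
covariant derivatives by $C\kappa$ at the centre of the chart, which is an
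arbitrary point of $M$. Hence $\|F^*\chi_1-\Theta(\phi)\|_{C^3(B_4)}\leq C\kappa$
in every chart.
\end{proof}

\section{Estimates for \texorpdfstring{$t\geq1$}{t>1}}\label{sec-long}

After time $1$ we shall use the gauge defined by the pair of Lemma
\ref{lem-restart}. So in this section we restart the clock, and let $(\sigma,\chi)$
be any \emph{closed} $(\kappa,3)$-flat pair. On the convex set
\[
 \cK=\{\theta\in\Omega^3(M):\ \theta\text{ is exact and }|\theta|\leq\delta\}
\]
we define, with the notation of \eqref{gauge},
\begin{align*}
 E(\theta)&=6\big(\Vol(\sigma)-\Vol(\sigma+\theta)\big)+3\|u\|^2+2\|\xi\|^2,\\
 I(\theta)&=\|\tau\|^2+\|du\|^2+\|d\xi\|^2 .
\end{align*}
The only consequence of flatness used in the next two lemmas is that
$|\rho|\leq\delta$. We write $O(\delta)$ for a quantity of size at most $C\delta$.

\begin{lem}\label{lem-convex}
For $\theta,\theta'\in\cK$ we have
\begin{gather}
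 E(\theta')\geq E(\theta)+DE_\theta(\theta'-\theta)+\tfrac12\|\theta'-\theta\|^2,
 \label{convex}\\
 \tfrac14\|\theta\|^2-4\|\rho\|^2\leq E(\theta)\leq2\|\theta\|^2+2\|\rho\|^2 .
 \label{coercive}
\end{gather}
\end{lem}
\begin{proof}
The quantities $u$ and $\xi$ are linear in $\theta$. Hence for any $3$-form $\gamma$,
\[
 D^2E_\theta(\gamma,\gamma)=-2\int\gamma\wedge D\Theta_{\sigma+\theta}(\gamma)
 +6\|u(\gamma)\|^2+4\|\xi(\gamma)\|^2 .
\]
Replacing $\sigma+\theta$ by $\sigma$, and $\chi$ by $*\sigma$, changes the
right-hand side by $O(\delta)\|\gamma\|^2$. After these replacements it equals
$2\|\gamma\|^2$, by \eqref{hessian}. So
$\|\gamma\|^2\leq D^2E_\theta(\gamma,\gamma)\leq3\|\gamma\|^2$ for small $\delta$,
which gives \eqref{convex}.

Next, $E(0)=0$. Since $\theta$ is exact and $\chi$ is closed,
\[
 DE_0(\theta)=-2\int\theta\wedge*\sigma=-2\int\theta\wedge\rho .
\]
Taylor's formula now gives
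\[
 \tfrac12\|\theta\|^2-2\|\theta\|\|\rho\|\leq E(\theta)
 \leq\tfrac32\|\theta\|^2+2\|\theta\|\|\rho\|,
\]
and \eqref{coercive} follows.
\end{proof}

The next lemma is the key step of the article.

\begin{lem}\label{lem-mono}
Let $\theta\in\cK$ and $\varphi=\sigma+\theta$. For every $2$-form $\beta$,
\begin{equation}\label{firstvar}
 DE_\theta(d\beta)=-2\int\beta\wedge
 \big(*_\varphi\tau+du\wedge\chi+d\xi\wedge\sigma\big).
\end{equation}
Along a solution of \eqref{gflow} with $\theta(t)\in\cK$ we have
\begin{equation}\label{mono}
 \frac d{dt}E(\theta)\leq-I(\theta).
\end{equation}
\end{lem}
\begin{proof}
Differentiating the definition of $E$ gives
\[
 DE_\theta(d\beta)=-2\int d\beta\wedge\psi+2\int u\,d\beta\wedge\chi
 +2\int\xi\wedge\sigma\wedge d\beta .
\]
Since $d\psi=-*_\varphi\tau$, $d\chi=0$ and $d\sigma=0$, Stokes' theorem gives
\eqref{firstvar}.

To prove \eqref{mono} we take $\beta=\tau+V\lrcorner\varphi$, and consider first the
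contribution of $\tau$. By \eqref{torsion}, $\tau\wedge\psi=0$, and
$\chi-\psi=O(\delta)$. Hence
\[
 \int\tau\wedge du\wedge\chi=\int\tau\wedge du\wedge(\chi-\psi)=O(\delta)I .
\]
Also $\int\tau\wedge d\xi\wedge\varphi=\int d\xi\wedge d\psi=0$, so
\[
 \int\tau\wedge d\xi\wedge\sigma=-\int\tau\wedge d\xi\wedge\theta=O(\delta)I .
\]
Finally, $\int\tau\wedge*_\varphi\tau=\|\tau\|^2+O(\delta)I$.

Now consider the contribution of $V\lrcorner\varphi$. This form is
$g_\varphi$-orthogonal to $\tau$, so $(V\lrcorner\varphi)\wedge*_\varphi\tau=0$. We
have $\|V\|^2\leq CI$. Replacing $\varphi$ by $\sigma$ and $\chi$ by $*\sigma$, and
using \eqref{alg1} for $\sigma$, we get
\[
 \int(V\lrcorner\varphi)\wedge(du\wedge\chi+d\xi\wedge\sigma)
 =3(V,du)+2(V,\curl\xi)+O(\delta)I .
\]
Since $V=du+\curl\xi$, these formulae add up to
\[
 -\frac12\frac{dE}{dt}
 =\|\tau\|^2+3\|du\|^2+2\|\curl\xi\|^2+5(du,\curl\xi)+O(\delta)I .
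\]

We use the closedness of the pair once more. As $d\sigma=0$, we have
$\int d\xi\wedge d\xi\wedge\sigma=0$, and so $\|\curl\xi\|=\|d\xi\|$ by
\eqref{alg2}. As $d\chi=0$,
\[
 (du,\curl\xi)=\int du\wedge d\xi\wedge*\sigma=\int du\wedge d\xi\wedge\rho
 =O(\delta)I .
\]
Therefore $dE/dt\leq-(2-C\delta)I$, which gives \eqref{mono} for small $\delta$.
\end{proof}

\begin{prop}\label{prop-long}
Let $(\sigma,\chi)$ be a closed $(\kappa,3)$-flat pair with $\kappa\leq\kappa_0$,
and let $\theta_0$ be an exact $3$-form such that
\[
 |\theta_0|\leq\kappa,\qquad \|\theta_0\|^2+\|\rho\|^2\leq\kappa^2v_\sigma(1).
\]
Then the solution of \eqref{gflow} starting at $\sigma+\theta_0$ exists for all
time, and
\[
 |\theta|\leq C\kappa,\qquad
 \int_0^\infty\|\tau\|^2dt\leq C\big(\|\theta_0\|^2+\|\rho\|^2\big).
\]
As $t\to\infty$, both $\tau$ and $V$ tend to zero exponentially in every
$C^k$-norm, and $\varphi(t)$ converges smoothly to a torsion-free $\GG_2$
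structure. If $\rho=0$, the limit is $\sigma$.
\end{prop}
\begin{proof}
The flow preserves the cohomology class, so $\theta(t)\in\cK$ for $t<T^*$. By
\eqref{mono} and \eqref{coercive},
\begin{equation}\label{global}
 \tfrac14\|\theta(t)\|^2+\int_0^tI\,ds\leq2\|\theta_0\|^2+6\|\rho\|^2
 \leq6\kappa^2v_\sigma(1).
\end{equation}
By volume doubling, $\fint_{B(p,1/2)}|\theta(t)|^2\leq C\kappa^2$ for all $p$ and
all $t<T^*$. Lemma \ref{lem-local} with $\ell=\frac12$ gives
$|\theta|+|\nabla\theta|\leq C\kappa$ for $1\leq t<T^*$, and Proposition
\ref{prop-short} covers $t\leq1$. Since $C\kappa<\delta$, \eqref{continuation} shows
that $T^*=\infty$. This proves the two displayed estimates. Lemma \ref{lem-local}
also shows that every space-time derivative of $\theta$ is bounded on
$M\times[1,\infty)$.

It remains to prove convergence, and only here do we use the first eigenvalue
$\lambda>0$ of $\Delta$ on exact $3$-forms. Given $\theta,\theta'\in\cK$, we can
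write $\theta'-\theta=d\beta$ with $\|\beta\|^2\leq\lambda^{-1}\|d\beta\|^2$. By
\eqref{convex} and \eqref{firstvar},
\[
 E(\theta)-E(\theta')\leq C\lambda^{-1/2}I(\theta)^{1/2}\|d\beta\|
 -\tfrac12\|d\beta\|^2\leq C\lambda^{-1}I(\theta).
\]
Let $E_*=\inf_{\cK}E$, which is finite by \eqref{coercive}. Then
$I\geq c\lambda(E-E_*)$ on $\cK$, so \eqref{mono} gives
\begin{equation}\label{decay}
 \int_t^\infty I\,ds\leq E(\theta(t))-E_*\leq e^{-c\lambda t}\big(E(\theta_0)-E_*\big).
\end{equation}
Thus the $L^2$-norms of $\tau$ and $V$ on $M\times[t,t+1]$ decay exponentially. All
their derivatives are bounded, so by interpolation every $C^k$-norm of $\tau$ and
$V$ decays exponentially. By \eqref{gflow} the same holds for $\pt_t\varphi$. Hence
$\varphi(t)$ converges smoothly. The limit is closed, is positive because it lies
within $C\kappa$ of $\sigma$, and has $\tau=0$.

If $\rho=0$, then $E_*=0$ and $E\geq\frac14\|\theta\|^2$ by \eqref{coercive}. In
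that case \eqref{decay} shows that $\theta(t)\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

We first pass from the gauge-fixed flow back to the Laplacian flow.

\begin{lem}\label{lem-ungauge}
In the situation of Proposition \ref{prop-long}, the Laplacian flow starting at
$\sigma+\theta_0$ exists for all time. It converges exponentially, in every
$C^k$-norm, to a point in the $\Diff^0(M)$-orbit of the limit of \eqref{gflow}.
\end{lem}
\begin{proof}
The Laplacian flow is $f_t^*\varphi(t)$, where $f_t$ is the flow of $-V$. In the
time variable $s=t/(1+t)\in[0,1)$, these diffeomorphisms are generated by
$-(1-s)^{-2}V$. Because $V$ decays exponentially, this vector field extends by zero
to $s=1$, continuously in every $C^k$-norm. So $f_t$ converges smoothly to its
time-one map, which belongs to $\Diff^0(M)$. The convergence of $f_t^*\varphi$ is
exponential because $\pt_t(f_t^*\varphi)=f_t^*d\tau$.
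\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The statement is invariant under scaling, so we may assume that $r=1$. Fix a small
$\kappa>0$, and let $\ell=\ell(\kappa)$ and $\sigma'$ be given by Lemma
\ref{lem-smooth}. If $\epsilon\leq c\kappa^2\ell^7$, then \eqref{hyp} implies that
\[
 |\varphi_0-\sigma'|_{\sigma'}\leq4\kappa,\qquad
 \cD(\varphi_0)\leq\kappa^2v_{\sigma'}(\ell).
\]
Multiply $\varphi_0$, $\sigma$ and $\sigma'$ by $\ell^{-3}$, keeping their names.
Then $(\sigma',\Theta(\sigma'))$ is $(\kappa,5)$-flat,
$|\varphi_0-\sigma'|_{\sigma'}\leq4\kappa$, and
$\cD(\varphi_0)\leq\kappa^2v_{\sigma'}(1)$.

Apply \S\ref{sec-short} to this pair, with $4\kappa$ in place of $\kappa$. The flow
\eqref{gflow} starting at $\varphi_0$ exists on $[0,1]$ and stays within $C\kappa$
of $\sigma'$. Hence the Laplacian flow exists on $[0,1]$, and its value at time $1$
is $f^*\sigma_1$, where $f\in\Diff^0(M)$ and $\sigma_1$ is as in Lemma
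\ref{lem-restart}.

By that lemma, the closed pair $(\sigma_1,\chi_1)$ and the form $\theta_0=0$ satisfy
the hypotheses of Proposition \ref{prop-long}, with $C\kappa$ in place of $\kappa$.
We choose $\kappa$ so that $4\kappa$ and $C\kappa$ are at most $\kappa_0$; this
makes $\kappa$, $\ell$ and $\epsilon$ absolute constants. By Lemma
\ref{lem-ungauge}, the Laplacian flow starting at $\sigma_1$ exists for all time and
converges exponentially to a torsion-free structure. Its pull-back by $f$ continues
the Laplacian flow of $\varphi_0$ to $[1,\infty)$. This proves long-time existence
and convergence.

By \eqref{evol}, the total increase in volume is one third of the space-time
integral of $|\tau|^2_\varphi$, which does not depend on the gauge. It is at most
$C\cD(\varphi_0)$ by Proposition \ref{prop-defect}, Lemma \ref{lem-restart} and
Proposition \ref{prop-long}.

Finally, both gauge-fixed flows, and the limit of the second, lie within $C\kappa$
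of $\sigma$ in $C^0$. The last assertion of the theorem follows if we also require
that $C\kappa\leq\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-joyce}]
The scalar curvature of $g_{\varphi_0}$ is $-\frac12|\tau|^2$, so
$|\nabla\varphi_0|\leq C/r$. Hence $\sigma=\varphi_0$ satisfies the bounds of
Theorem \ref{thm-main} at the scale $cr$. Since
$v_{\varphi_0}(r)\leq Cv_{\varphi_0}(cr)$ by the Bishop--Gromov inequality, the
first assertion follows after decreasing $\epsilon$.

Under the hypotheses of Theorem \ref{thm-joyce}, let
$r'=c\min(K_2,K_3^{-1/2})\,r$. Then $|Rm|\leq(r')^{-2}$, and the injectivity radius
bound gives $v_{\varphi_0}(r')\geq c(r')^7$. On the other hand,
$\cD(\varphi_0)\leq K_1^2r^{7+2\alpha}$. So the first assertion applies at the scale
$r'$ when $r$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-stab}]
Taking $\chi=\Theta(\bar\varphi)$ in the definition of $\cD$ gives
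$\cD(\varphi_0)\leq C\|\varphi_0-\bar\varphi\|^2_{L^2}$. So convergence follows from
Theorem \ref{thm-main} with $\sigma=\bar\varphi$.

Suppose that $\varphi_0\in[\bar\varphi]$. By the torsion-free case of Lemma
\ref{lem-smooth}, we can rescale so that the closed pair
$(\bar\varphi,\Theta(\bar\varphi))$ is $(\kappa_0,3)$-flat. If $\epsilon$ is smaller
than an absolute constant, then $\theta_0=\varphi_0-\bar\varphi$ satisfies the
hypotheses of Proposition \ref{prop-long}, with $\rho=0$. The gauge-fixed flow
therefore converges to $\bar\varphi$, and Lemma \ref{lem-ungauge} completes the
proof.
\end{proof}

\begin{rem}\label{rem-sharp}
Corollary \ref{cor-joyce} fails with $\epsilon=7$. Let $M$ be the compact
nilmanifold of Fern\'andez \cite{Fernandez}, which has an invariant coframe with
$de^6=e^{12}$, $de^7=e^{13}$ and $de^i=0$ for $i\leq5$; see also \cite{Bryant}.
Define $\varphi_s$ by the formula for $\phi$, with $se^6$ and $se^7$ in place of
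$e^6$ and $e^7$. This form is closed. As $s\to0$ its curvature is $O(s^2)$ and its
diameter stays bounded. So for small $s$ we can choose $r$ larger than the diameter
with $|Rm|\leq r^{-2}$, and taking $\chi=0$ gives
\[
 \cD(\varphi_s)\leq7\Vol(\varphi_s)=7v_{\varphi_s}(r).
\]
But $\pi_1(M)$ is not virtually abelian, so by the Cheeger--Gromoll theorem $M$ has
no Ricci-flat metric, and hence no torsion-free $\GG_2$ structure.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BMR} J.~Bemelmans, M.~Min-Oo and E.~A.~Ruh, \emph{Smoothing Riemannian
metrics}, Math. Z. \textbf{188} (1984), 69--74.

\bibitem{Bryant} R.~L.~Bryant, \emph{Some remarks on $\GG_2$-structures},
Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109;
arXiv:math/0305124.

\bibitem{BX} R.~L.~Bryant and F.~Xu, \emph{Laplacian flow for closed
$\GG_2$-structures: short time behavior}, arXiv:1101.2004.

\bibitem{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini,
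\emph{$\GG_2$-manifolds and associative submanifolds via semi-Fano $3$-folds}, Duke
Math. J. \textbf{164} (2015), 1971--2092.

\bibitem{DK} A.~Deruelle and K.~Kr\"oncke, \emph{Stability of ALE Ricci-flat
manifolds under Ricci flow}, J. Geom. Anal. \textbf{31} (2021), 2829--2870.

\bibitem{Fernandez} M.~Fern\'andez, \emph{An example of a compact calibrated
manifold associated with the exceptional Lie group $\GG_2$}, J. Differential Geom.
\textbf{26} (1987), 367--370.

\bibitem{Hamilton} R.~S.~Hamilton, \emph{A compactness property for solutions of
the Ricci flow}, Amer. J. Math. \textbf{117} (1995), 545--572.

\bibitem{Hitchin} N.~Hitchin, \emph{The geometry of three-forms in six and seven
dimensions}, arXiv:math/0010054.

\bibitem{Joyce96} D.~D.~Joyce, \emph{Compact Riemannian $7$-manifolds with holonomy
$\GG_2$. I}, J. Differential Geom. \textbf{43} (1996), 291--328.

\bibitem{Joyce} D.~D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford
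University Press, 2000.

\bibitem{JK} D.~Joyce and S.~Karigiannis, \emph{A new construction of compact
torsion-free $\GG_2$-manifolds by gluing families of Eguchi--Hanson spaces},
J. Differential Geom. \textbf{117} (2021), 255--343; arXiv:1707.09325.

\bibitem{KL} H.~Koch and T.~Lamm, \emph{Geometric flows with rough initial data},
Asian J. Math. \textbf{16} (2012), 209--235.

\bibitem{Kovalev} A.~Kovalev, \emph{Twisted connected sums and special Riemannian
holonomy}, J. Reine Angew. Math. \textbf{565} (2003), 125--160.

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva,
\emph{Linear and quasi-linear equations of parabolic type}, American Mathematical
Society, 1968.

\bibitem{LL} C.~Li and Y.~Li, \emph{$C^0$ stability of torsion-free $\GG_2$
structures along the Laplacian flow}, arXiv:2611.26144.

\bibitem{LW} J.~D.~Lotay and Y.~Wei, \emph{Stability of torsion-free $\GG_2$
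structures along the Laplacian flow}, J. Differential Geom. \textbf{111} (2019),
495--526; arXiv:1504.07771.

\bibitem{SSS} O.~C.~Schn\"urer, F.~Schulze and M.~Simon, \emph{Stability of
Euclidean space under Ricci flow}, Comm. Anal. Geom. \textbf{16} (2008), 127--158.

\bibitem{Shi} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian
manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

\bibitem{Simon} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the
direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002),
1033--1074.

\bibitem{Taylor} M.~E.~Taylor, \emph{Partial differential equations III: nonlinear
equations}, 2nd ed., Springer, 2011.

\bibitem{XY} F.~Xu and R.~Ye, \emph{Existence, convergence and limit map of the
Laplacian flow}, arXiv:0912.0074.

\end{thebibliography}
\end{document}
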